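# Coloring in one pass: a factorial threshold and nearly polynomial hardness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the space needed to distinguish χ(G) ≤ q from χ(G) ≥ Q in one pass over an adversarial insertion-only edge stream. For all constants 3 ≤ q < Q, we show that truly subquadratic space suffices **if and only if Q > q!**. We also show that near-linear space cannot handle any constant gap. For example, it cannot distinguish 4-colorable graphs from graphs containing a clique of size $n^{1/\mathrm{poly}(\log^* n)}$. For 4-colorable graphs, hardness was previously known only up to Q = 9.

## 1. Introduction

The edges of a simple $n$-vertex graph $G$ arrive in adversarial order and are read once. Let $\mathrm{Gap}(q,Q)$ be the problem of distinguishing $\chi(G)\le q$ from $\chi(G)\ge Q$ with success probability $2/3$. Only space is measured. We write $\omega(G)$ for the clique number.

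Assadi, Sundaresan and Yazdanyar [ASY] asked for which $q<Q$ this problem has a nontrivial algorithm. In particular, they asked whether some $Q=f(q)$ suffices, and what can be done in semi-streaming space, meaning $\tilde O(n)$ bits.

### Previous results

- [ASY] proved an $n^{2-o(1)}$ lower bound for $Q=2^{\Theta(q)}$ when $q=o(\sqrt{\log n})$. They proved an $n^{1+\Omega(1/\log\log n)}$ lower bound for the same gap when $q=o(\log n/\log\log n)$.
- [ASY] gave an algorithm with space $\tilde O((nq/Q)^2)$. For polylogarithmic $q$, they showed it is optimal if deletions are allowed.
- Thoumi [T] gave a randomized $\tilde O(n^{3/2})$-space algorithm for $\mathrm{Gap}(3,7)$, and hence a semi-streaming algorithm for $\mathrm{Gap}(3,n^{1/3})$. That paper also proves an $\Omega(n^2/q^5)$ lower bound for $Q=(q-1)^2$.

To my knowledge, no truly subquadratic algorithm was known for any constants $Q>q\ge4$. For fixed $q$, semi-streaming algorithms had not been ruled out even for large constant $Q$.

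### New results

Let $F_i$ be the Fibonacci numbers, with $F_{-1}=1$, $F_0=0$, $F_1=1$. Put $\varepsilon_q=1/F_{2q-3}$, so that $\varepsilon_3=1/2$, $\varepsilon_4=1/5$ and $\varepsilon_5=1/13$.

**Theorem 1 (the threshold is $q!$).** Fix $q\ge3$.

- **(a)** A deterministic one-pass algorithm with $O_q(n^{2-\varepsilon_q}\log n)$ bits outputs either a proper $q!$-coloring of $G$ or a subgraph that is not $q$-colorable. In particular, it solves $\mathrm{Gap}(q,q!+1)$.
- **(b)** Distinguishing $\chi(G)\le q$ from $\omega(G)\ge q!$ requires $n^2e^{-O_q(\sqrt{\log n})}$ bits.
- **(c)** Distinguishing $\chi(G)\le3$ from $\omega(G)\ge9$ requires $\Omega(n^{3/2})$ bits.

Parts (a) and (b) determine exactly which constant pairs $(q,Q)$ admit space $n^{2-\Omega(1)}$. Part (c) shows that the exponent in (a), and in [T], is optimal for $q=3$.

**Theorem 2 (large gaps need superlinear space).** There is an absolute constant $c>0$ such that the following hold for all large $n$.

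- **(a)** For $5\le Q\le n^{c/(\log^*n)^7}$, distinguishing $\chi(G)\le4$ from $\omega(G)\ge Q$ requires $n^{1+c/(\log^*Q)^3}$ bits.
- **(b)** For $4\le Q\le 2^{c(\log n/\log\log n)^{1/3}}$, distinguishing $\chi(G)\le3$ from $\omega(G)\ge Q$ requires $n^{1+c/(\log^2Q\,\log\log Q)}$ bits.
- **(c)** For every fixed $j$ there is $c_j>0$ such that distinguishing $\chi(G)\le\log^{(j)}n$ from $\omega(G)\ge n^{c_j}$ requires $n^{1+c_j}$ bits. Here $\log^{(j)}$ is the $j$-fold iterated logarithm.

Theorem 2(a) improves the second lower bound of [ASY] in all three parameters: $q$ is constant, the gap is larger, and the space is larger.

**Corollary 3.** For every fixed $q\ge4$, semi-streaming space solves $\mathrm{Gap}(q,Q)$ for $Q=n^{(1-\varepsilon_q)/(2-\varepsilon_q)}=n^{1/2-\Omega_q(1)}$, but not for $Q=n^{c/(\log^*n)^7}$.

*Proof.* The lower bound is Theorem 2(a). For the upper bound, [ASY, Lemma 8.2] states the following. If $L$ is an integer and each vertex is kept independently with probability $2\ln n/L<1$, then the induced subgraph has chromatic number at least $\chi(G)/L-1$ with probability at least $1/2$. Take $L=\lfloor Q/(q!+2)\rfloor$ and run Theorem 1(a) on a constant number of samples. With high probability each has $\tilde O(n/Q)$ vertices. ∎

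### Ideas from earlier work

The algorithm extends Thoumi's use of anchor vertices and spanning forests. The new ingredient is a hierarchy of anchor lists, from which the useful anchors are selected only after a coloring is known.

Theorem 1(b) uses the recursive clique structure of [ASY] and a recoloring step like that of [T].

Theorem 2 uses nearly orthogonal directions in a grid [FLN+], revealed one at a time as in [K], and a standard Index-type information argument. Its $\log^*$ comes from distributed symmetry breaking [CV, L]. Bounds of a similar shape were recently proved for *online* coloring, by different constructions, by Li [Li] and Faghfoor Maghrebi [FM]. The latter also exploits shift graphs.

### Conventions

In lower bounds, an $s$-bit algorithm has $2^s$ states, arbitrary transitions and free randomness. We compare two input distributions, so by averaging we may fix the randomness. A correct algorithm must separate the two distributions by nearly $1/3$ in total variation distance (TV).

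Information is measured in nats. We use Pinsker's inequality, and the fact that $\sum_i I(X_i;\Pi)\le H(\Pi)$ for independent $X_i$. We also use Hoeffding's bound $\Pr[|\langle a,\xi\rangle|>t]\le2e^{-t^2/(2\|a\|_2^2)}$ for a uniform sign vector $\xi$.

## 2. The algorithm: proof of Theorem 1(a)

Put $k=q-2$ and $\rho=n^{\varepsilon_q}$. Define
$$N_0=P_0=1,\qquad P_{i+1}=P_iN_i,\qquad N_{i+1}=\rho P_iN_i^2 .$$
By induction, $N_i=\rho^{F_{2i}}$ and $P_i=\rho^{F_{2i-1}-1}$. Hence $P_kN_k=P_{k+1}=n/\rho$.

**Data.** Each vertex $v$ has append-only lists $W_1(v),\dots,W_k(v)$ of neighbors. An *$i$-signature* of $v$ is a tuple in $W_1(v)\times\dots\times W_i(v)$. Every vertex has the empty $0$-signature. Let $A(\tau)$ be the set of vertices that currently have signature $\tau$. This set only grows.

The algorithm keeps a buffer of edges. For $0\le i<k$ and an $i$-signature $\tau$ of $u$, let
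$$D(u,\tau)=\{v:\ uv\text{ is in the buffer and }W_{i+1}(v)\cap A(\tau)=\emptyset\}.$$
For every ordered pair $(\tau,\tau')$ of $k$-signatures, it also keeps a bipartite forest between a left copy of $A(\tau)$ and a right copy of $A(\tau')$.

**Update.** Put the arriving edge in the buffer. Then:

1. While some $i$-signature $\tau$ of some $u$, with $i<k$, has $|D(u,\tau)|\ge n/(\rho P_i)$, append $u$ to $W_{i+1}(v)$ for all $v\in D(u,\tau)$.
2. Remove each buffered edge $uv$ such that $v$ lies in no $D(u,\cdot)$ and $u$ lies in no $D(v,\cdot)$. On removing it, consider every $k$-signature $\tau$ of $u$ and $\tau'$ of $v$. Add the edge to the forest of $(\tau,\tau')$ unless it would close a cycle.

Let $H\subseteq G$ consist of the final buffer, the forest edges, and all edges $vw$ with $w\in W_i(v)$ for some $i$.

**Space.** We claim that at most $N_i$ distinct $i$-signatures ever occur, and that each vertex has at most $P_i$ of them. This holds for $i=0$. Assume it for $i$.

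Once step 1 appends to $W_{i+1}(v)$ on behalf of $\tau$, that list meets $A(\tau)$ forever. Hence $|W_{i+1}(v)|\le N_i$, and each $\tau$ triggers step 1 at most $\rho P_i$ times. So at most $\rho P_iN_i$ distinct vertices occur in the lists $W_{i+1}$. This proves the claim for $i+1$.

After an update, the buffer has at most $\sum_{i<k}nP_i\cdot n/(\rho P_i)=kn^2/\rho$ edges. The lists have at most $knN_k\le kn^2/\rho$ entries. The forests have at most
$$\sum_{\tau,\tau'}\big(|A(\tau)|+|A(\tau')|\big)\le2N_k\cdot nP_k=2n^2/\rho$$
edges. Each record takes $O_q(\log n)$ bits.

**Lemma 4.** A proper $q$-coloring $\phi$ of $H$ yields a proper $q!$-coloring of $G$.

*Proof.* For each $v$, define $c_1(v),\dots,c_k(v)$ in order. Let $w_i(v)$ be the *earliest* entry of $W_i(v)$ whose color is not among $c_1(v),\dots,c_{i-1}(v)$, and put $c_i(v)=\phi(w_i(v))$. If there is no such entry, let $c_i(v)$ be any color different from the preceding ones and from $\phi(v)$. The sequence
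$$\Phi(v)=(c_1(v),\dots,c_k(v),\phi(v))$$
consists of $q-1$ distinct colors, so $\Phi$ takes at most $q!$ values. It is proper on $H$.

Consider an edge $uv$ that left the buffer, and suppose $c_i(u)=c_i(v)=c_i$ for all $i$. We show by induction that $w_i(u)$ and $w_i(v)$ exist and were already listed when $uv$ left.

Suppose this holds up to some $i<k$. At that moment $\tau=(w_1(u),\dots,w_i(u))$ was a signature of $u$, and $v\notin D(u,\tau)$. So $W_{i+1}(v)$ already contained some $z\in A(\tau)$. The vertex $z$ is adjacent in $H$ to every entry of $\tau$, so $\phi(z)\notin\{c_1,\dots,c_i\}$. Therefore $w_{i+1}(v)$ exists and is listed no later than $z$. The argument for $w_{i+1}(u)$ is symmetric.

It follows that $uv$ was offered to the forest of $\tau=(w_i(u))_{i\le k}$ and $\tau'=(w_i(v))_{i\le k}$. Thus $H$ contains an odd walk from $u$ to $v$ inside $A(\tau)\cup A(\tau')$. Every vertex of this set avoids the colors $c_1,\dots,c_{q-2}$. The walk therefore alternates between the two remaining colors, and $\phi(u)\ne\phi(v)$. ∎

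At the end of the stream, search exhaustively for a $q$-coloring of $H$. Output $\Phi$ if one exists, and output $H$ otherwise. This proves Theorem 1(a). For fixed $q$, everything except this search takes polynomial time.

## 3. Matching lower bounds: proof of Theorem 1(b, c)

Fix the space $s$. A *gadget with $r$ groups* consists of distributions $\mathcal Y,\mathcal N_1,\dots,\mathcal N_r$. Each generates an edge stream and a list of disjoint vertex sets $U_1,\dots,U_r$, called groups. We require that:

- under $\mathcal Y$, the union of the groups is independent;
- under $\mathcal N_l$, the group $U_l$ is a clique.

The gadget has *error* at most $\delta$ if, for every deterministic $s$-bit algorithm, every initial state and every $l$, the laws of (final state, list of groups) under $\mathcal Y$ and $\mathcal N_l$ are within TV distance $\delta$. The *trivial gadget* has $r$ singleton groups, no edges, and error $0$.

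Take $k\ge2$ gadgets on disjoint vertex sets. A *transversal* chooses one group index from each gadget. To *insert* it is to stream all edges between different groups among the $k$ chosen.

**Lemma 5 (composition).** Let $\mathcal H$ be a family of $3m$ transversals, any two meeting at most once, partitioned into $m$ triples. Let $E_1,\dots,E_r$ be a random list of triples in which each $E_l$ is uniformly distributed. Suppose that, whenever one transversal is chosen from each listed triple, the chosen transversals are disjoint and no other member of $\mathcal H$ meets their union twice.

If the given gadgets have errors $\delta_1,\dots,\delta_k$, then the following is a gadget with error at most $\sum_c\delta_c+\sqrt{6s/m}$.

- **$\mathcal Y$:** Stream independent samples of the $k$ old distributions $\mathcal Y$. Independently for each triple $E$, choose a uniform ordered pair $(X_E,T_E)$ of distinct members, and insert $X_E$. Draw the list independently. The $l$-th new group is the union of the old groups indexed by $T_{E_l}$.
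- **$\mathcal N_l$:** Do the same with two changes. Set $T_{E_l}=X_{E_l}$. If this transversal is $(l_1,\dots,l_k)$, sample the $c$-th old gadget from its distribution $\mathcal N_{l_c}$.

*Proof.* Under $\mathcal Y$, no inserted transversal is one of the $T_{E_l}$, so each meets their union at most once. The union of the new groups is therefore independent. Under $\mathcal N_l$, the $l$-th group consists of $k$ completely joined cliques.

To bound the error, start from $\mathcal N_l$ and condition on $X$, $T$ and the list of triples. Replace the old distributions $\mathcal N_{l_c}$ by $\mathcal Y$ one at a time. The final state and the new groups depend on gadget $c$ only through its groups and the state after its stream. So these replacements cost at most $\sum_c\delta_c$.

The old gadgets are now independent of $X$, $T$ and the list. Condition on their outcomes, so that the final state $\Pi$ is a function of $X$. Given $T$, the $X_E$ are independent, and hence
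$$\sum_E I(X_E;\Pi\mid T)\le s.$$

Fix $E$. For $x\in E$, let $P_x$ be the law of $(\Pi,T_{-E})$ given $X_E=x$. Further conditioning on $T_E$ does not change this law. Put $\gamma_E=\max_{x,y\in E}\mathrm{TV}(P_x,P_y)$. With probability $1/3$, the value of $T_E$ leaves $X_E$ uniform on a fixed maximizing pair. Pinsker's inequality then gives
$$I(X_E;\Pi\mid T)=I(X_E;\Pi,T_{-E}\mid T_E)\ge\gamma_E^2/6 .$$

Finally, condition on the list and write $E=E_l=\{x,y,z\}$. In both remaining experiments $T_E$ is uniform. Given $T_E=x$, the law of $(\Pi,T_{-E})$ is $P_x$ in one and $(P_y+P_z)/2$ in the other. Their distance is at most $\gamma_E$. Since $E_l$ is uniform, the average distance is at most $\sqrt{6s/m}$. ∎

**Proof of Theorem 1(b).** We use Behrend's construction [B], in the form found in [A]. For fixed $k$ there is $S\subseteq[N]$ of size $Ne^{-O_k(\sqrt{\log N})}$ in which $az+a'z'=(a+a')z''$, with $1\le a,a'\le k$, forces $z=z'=z''$.

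Let $\Gamma_1$ be the trivial gadget with $\lfloor n/q!\rfloor$ groups. Suppose $\Gamma_{k-1}$ has $r$ groups. We build $\Gamma_k$ from $k$ disjoint copies of it.

Take such a set $S\subseteq[\lfloor r/2k\rfloor]$ with $3$ dividing $|S|$. Let $\mathcal H$ consist of the transversals
$$h(x,z)=(x+z,\,x+2z,\,\dots,\,x+kz),\qquad x\in[\lfloor r/2\rfloor],\ z\in S.$$
Any two meet at most once. Partition the transversals with each given $x$ into triples. The random list consists of all triples of a uniformly random $x$, in uniformly random order.

Transversals with the same $x$ are disjoint. Suppose $h(x',z')$ meets $h(x,z_1)$ in coordinate $a$ and $h(x,z_2)$ in coordinate $b>a$. Then $az_1+(b-a)z'=bz_2$, so $z'=z_1=z_2$ and $x'=x$. Thus Lemma 5 applies.

The groups of $\Gamma_k$ have size $k!$. Under $\mathcal Y$, the graph of $\Gamma_k$ is $k$-colorable, by induction. In copy $c$ of $\Gamma_{k-1}$, give color $c$ to the union of the groups, which is independent. Color the rest of that copy with the other $k-1$ colors. Every new edge joins groups of different copies, so it is properly colored.

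Hence $\Gamma_q$ has at most $n$ vertices, is $q$-colorable under $\mathcal Y$, and contains $K_{q!}$ under $\mathcal N_1$. Every composition has $m\ge m_0:=n^2e^{-O_q(\sqrt{\log n})}$, so the error is $O_q(\sqrt{s/m_0})$. Correctness forces $s=\Omega_q(m_0)$. ∎

**Proof of Theorem 1(c).** Let $t=\Theta(\sqrt n)$ be a multiple of $3$ with $9t^2\le n$.

First compose two trivial gadgets with $t^2$ vertices each. Let $\mathcal H$ be the edge set of $t$ disjoint copies of $K_{t,t}$, with triples formed inside copies. List one random triple from each copy, in random order. The result has $t$ groups, one pair in each copy.

Compose this with a trivial gadget $W$ on $t^2$ vertices, using all $t^3$ transversals and listing a single random triple. The result has one group $U$, of size $3$, and error $O(\sqrt{s/t^3})$.

Under $\mathcal Y$, this gadget has a $3$-coloring in which $U$ is monochromatic. Give $U$ color 1, the rest of $W$ color 2, and the other pairs color 3. In each copy of $K_{t,t}$, color the remaining vertices with the two colors not used on its pair.

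Stream three independent copies of the gadget, then completely join their three groups to one another. Under $\mathcal Y^3$ the graph is $3$-colorable, by permuting colors. Under $\mathcal N_1^3$ it contains $K_9$. The errors add, so $s=\Omega(t^3)$. ∎

## 4. Hiding a clique among decoys

For Theorem 2, we hide each edge of a random clique among many *decoys*. A decoy is drawn from the distribution of that edge given the randomness revealed so far. This makes the clique invisible to a small-space algorithm. The main task is to show that all the decoys together have small chromatic number.

### 4.1 The construction

Let $Y\subseteq\{0,1\}^p$ consist of $Q\ge p$ vectors, each of Hamming weight at most $k$. Let $0<\eta\le1/16$. For a small absolute constant $c_0$, set
$$\epsilon=\frac{c_0\eta^2}{\ln(k/\eta)},\quad Z=n^\epsilon,\quad d=\Big\lceil\frac{10^4\ln Z}{\eta^2}\Big\rceil,\quad m=\Big\lceil\frac{kd}{\ln Z}\Big\rceil,\quad M=\lceil nZ^6\rceil .$$
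In every application we will have $Q\le Z$ and $Z\to\infty$.

Let $B_0=\{-m,\dots,m\}^d$ and $B_1=\{-m-k,\dots,m+k\}^d$. Then $|B_1|/|B_0|\le e^{kd/m}\le Z$. Since $m=O(k/\eta^2)$, we also have $\ln|B_1|=O(c_0\ln n)$. Choose $c_0$ so that $Q|B_1|\le n^{1/4}$ and $Z^{10}\le n^{1/1000}$.

Put $h=\lfloor n/(Q|B_1|)\rfloor$. The vertex set is $Y\times B_1\times[h]$, padded with isolated vertices. The second coordinate of a vertex is its *position*.

A *seed* $\zeta$ consists of the following independent uniform choices: a point $x\in B_0$, tags $\sigma_y\in[h]$ for $y\in Y$, and *directions* $\xi_1,\dots,\xi_p\in\{\pm1\}^d$. It defines $Q$ vertices
$$v_y(\zeta)=\Big(y,\ x+\sum_jy_j\xi_j,\ \sigma_y\Big),\qquad y\in Y.$$
An *$i$-resample* of $\zeta$ keeps $\xi_1,\dots,\xi_i$ and redraws everything else. The *level* of a pair $\{y,y'\}$ is the first coordinate in which $y$ and $y'$ differ.

Draw a seed $\zeta$. The stream has one block for each pair $\{y,y'\}$, in nondecreasing order of level. A block of level $i$ is generated as follows.

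- **YES stream.** Draw $M$ independent $i$-resamples $\zeta'$. Discard those that fail a *filter*, which is a predicate of $(i,\zeta')$ specified in each application. Stream the remaining edges $v_y(\zeta')v_{y'}(\zeta')$, omitting repetitions.
- **NO stream.** Do the same, but before filtering replace one uniformly chosen resample by $\zeta$ itself.

If $\zeta$ passes every filter, the NO graph contains $K_Q$.

**Lemma 6.** If $s\le nZ$, the final states on the two streams are within TV distance $o(1)$.

*Proof.* Change the blocks from NO to YES, starting with the first. Consider one such change, at a block of level $i$. Condition on $\xi_1,\dots,\xi_i$ and on all earlier blocks. Those blocks are YES blocks of level at most $i$, so $\zeta$ is still distributed as a fresh $i$-resample.

The state $\Pi$ after this block is a function of $M$ independent resamples $\zeta_1,\dots,\zeta_M$. In one experiment, $\zeta=\zeta_J$ for a uniform $J$. In the other, $\zeta$ is independent of them. The two laws of $(\Pi,\zeta)$ are therefore within distance
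$$\frac1M\sum_{j=1}^M\sqrt{I(\Pi;\zeta_j)/2}\le\sqrt{s/M}.$$
In both experiments, the later blocks are generated from $\zeta$ and fresh randomness in the same way. Summing over blocks gives $Q^2\sqrt{s/M}\le Z^{-1/2}$. ∎

To obtain a lower bound of $n^{1+\epsilon}$, it now suffices to show that, with probability $1-o(1)$, the seed passes the filters and the YES graph is $q$-colorable.

Call the directions *typical* if $|\langle\xi_i,\xi_j\rangle|\le\eta d$ for all $i\ne j$. By Hoeffding's bound, this fails with probability at most $2p^2Z^{-5000}=o(1)$. When coloring the YES graph, we fix typical directions. All resamples are then independent.

### 4.2 Repairing rare bad edges

Our colorings will fail on a small fraction of the decoys. The tags make the graph locally sparse, and this lets us repair the failures without extra colors.

**Lemma 7.** Fix the directions, and declare some vertex pairs *bad*. Suppose each block has an exceptional event for a resample such that:

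- the event depends only on the redrawn directions and has probability at most $Z^{-2010}$;
- outside the event, a resample that passes the filter does not give a bad pair.

Then, with probability $1-o(1)$, the YES graph $G$ has a vertex set $S$ with these properties:

1. $S$ contains both ends of every bad edge of $G$.
2. $G[S]$ is $3$-colorable.
3. Distinct vertices of $S$ are at distance more than $30$ in $G-E(G[S])$.

*Proof.* Put $\Delta=Z^{10}$. Let $p_e$ be the expected number of resamples that pass the filter and give the pair $e$. Conditional on the redrawn directions, a resample hits a given vertex with probability at most $1/(|B_0|h)$. It hits a given pair with probability at most $1/(|B_0|h^2)$. Since $QM/(|B_0|h)\le4Z^9\le\Delta$, we get
$$\sum_{e\ni u}p_e\le\Delta,\qquad\sum_{\text{bad }e\ni u}p_e\le\Delta^{-200},\qquad p_e\le\Delta/h\le n^{-1/2}.$$
By independence, a fixed simple graph appears in $G$ with probability at most the product of its $p_e$.

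Consider configurations consisting of a tree on $v\le3\log_2n$ vertices, $b$ designated bad tree edges, and $c$ further edges on the same vertices. There are at most $4^v$ rooted tree shapes and $2^v$ designations. Also $v^2n^{-1/2}\le n^{-2/5}$. Summing over embeddings, the expected number of such configurations in $G$ is at most
$$n\,(8\Delta)^v\,\Delta^{-200b}\,n^{-2c/5}.\tag{1}$$
Consequently the following hold with probability $1-o(1)$.

**(A)** No subgraph on at most $\log_2n$ vertices has minimum degree at least $3$. A connected one would give a configuration with $v\ge4$, $b=0$ and $c=\lceil v/2\rceil+1$. Then (1) is at most $n^{0.6-0.19v}$, which sums to $o(1)$.

**(B)** No configuration has $\log_2n\le v\le3\log_2n$ and $b+c\ge v/120$. We may assume $b+c=\lceil v/120\rceil$. Since $n^{-2/5}\le\Delta^{-200}$, the bound (1) is at most $n(8\Delta^{-2/3})^v\le n4^{-v}$. The sum over $v,b,c$ is $o(1)$.

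Now grow a subgraph $J$. First add the bad edges of $G$, one at a time. Then, while $G-E(J)$ has a path of length at most $30$ between distinct vertices of $J$, add a shortest such path. Its interior avoids $J$.

Throughout, a component of $J$ with $v$ vertices, $b_0$ bad edges and cycle rank $c$ satisfies
$$v\le60(b_0+c)-30 .$$
In the first phase this follows from $v\le b_0+1$. Each later step adds at most $29$ vertices, and either merges two components or raises a cycle rank by one. Both cases preserve the inequality.

A spanning tree of the component has $b\ge b_0-c$ bad edges, so $b+c\ge\max(b_0,c)\ge v/120$. One step takes the largest component size from $v$ to at most $2v+30$. By (B), no component ever reaches $\log_2n$ vertices.

Let $S=V(J)$ at termination. The stopping rule gives $J=G[S]$ and property 3. By (A), $J$ is $2$-degenerate, and hence $3$-colorable. ∎

**Lemma 8.** Let $q\in\{3,4\}$, and let $\theta$ assign to each vertex a unit vector in $\mathbb R^{q-1}$. Call a pair $uv$ bad if $\|\theta(u)+\theta(v)\|>1/4$. If $G$ has a set $S$ as in Lemma 7, then $\chi(G)\le q$.

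*Proof.* Inscribe a regular simplex with vertices $a_1,\dots,a_q$ in the unit sphere, and color each unit vector by a nearest $a_i$. Its inner product with that $a_i$ is at least $1/(q-1)$. So two vectors of the same color have a sum of norm at least $2/3$.

Let $\kappa$ be a proper $3$-coloring of $G[S]$, and put $G'=G-E(G[S])$. For each $u\in S$, choose a planar rotation through an angle $\alpha_u\le\pi$ that takes $\theta(u)$ to $a_{\kappa(u)}$. If $v$ is at distance $j\le15$ from $u$ in $G'$, rotate $\theta(v)$ in the same plane through $(1-j/15)\alpha_u$. By property 3, these instructions do not conflict.

Rounding now agrees with $\kappa$ on $S$. An edge of $G'$ is not bad. Either neither of its ends moves, or they are rotated in one plane through angles differing by at most $\pi/15$. The sum of its two vectors then has norm at most $1/4+\pi/15<2/3$, so the edge is properly colored. ∎

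## 5. Three colors: proof of Theorem 2(b)

Round $Q$ up to a power of two, $2^p$. Take $Y=\{0,1\}^p$, $k=p$ and $\eta=1/(100p)$, with no filter. Then $\epsilon=\Theta(1/(p^2\log p))$. In the stated range, $Q\le Z$ and $Z\to\infty$.

Put $\Xi=\sum_j\xi_j$. Typicality gives $|\langle\xi_i,\Xi\rangle/d-1|\le0.01$ for every $i$, and $\|\Xi\|_2^2\le2pd$. Give a vertex at position $z$ the unit vector
$$\theta=\exp\big(\mathrm i\pi\langle z,\Xi\rangle/d\big)\in\mathbb C=\mathbb R^2.$$

The positions of the ends of a level-$i$ decoy differ by $\pm\xi_i+\sum_{j>i}c_j\xi'_j$. Here the $c_j\in\{0,\pm1\}$ are fixed by the block, and the $\xi'_j$ are redrawn. By Hoeffding's bound,
$$\Pr\Big[\Big|\Big\langle\sum_{j>i}c_j\xi_j',\Xi\Big\rangle\Big|>0.01d\Big]\le2e^{-\eta^2d/4}\le Z^{-2010}.$$
Outside this event, the two phases differ by $\pm\pi$ up to an error of $0.02\pi$. The sum of the two vectors then has norm less than $1/4$.

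By Lemmas 7 and 8, the YES graph is $3$-colorable with probability $1-o(1)$. The NO graph always contains $K_Q$. Lemma 6 completes the proof. ∎

## 6. Four colors: proof of Theorem 2(a, c)

In Section 5, the errors from all $p$ directions accumulate. The next lemma avoids this by moving from the circle to the $2$-sphere. Lipschitz constants on $\mathbb R^Q$ refer to the $\ell_\infty$ norm, and $e_1,\dots,e_Q$ is the standard basis.

**Lemma 9.** There is an $O(\log^*Q)$-Lipschitz map $\Theta:\mathbb R^Q\to S^2$ such that
$$\|\Theta(g)+\Theta(g+e_a)\|\le1/8\qquad\text{whenever }g_1=\dots=g_a=0 .$$

The idea is to count the leading ones of $g$ in a Lipschitz way, turning through $\pi$ for each. The count must be capped. Beyond the cap, the indices of the leading ones drive a local clock, which keeps the signs alternating.

### 6.1 A Lipschitz counter

For $0\le t<1/2$, scan $g_1,g_2,\dots$ and stop just before the first coordinate at distance more than $t$ from $\{0,1\}$, if there is one. Let $\mathrm{word}_t(g)$ be the increasing list of scanned indices $j$ with $g_j>1/2$. Let $\lambda_t(g)$ be its length. Two facts are immediate.

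- **(W1)** If $t+\|g-g'\|_\infty\le t'<1/2$, then $\mathrm{word}_t(g)$ is a prefix of $\mathrm{word}_{t'}(g')$.
- **(W2)** If $g_1=\dots=g_a=0$, then $\mathrm{word}_t(g+e_a)$ is $a$ followed by $\mathrm{word}_t(g)$.

For integers $K\ge r\ge1$, define
$$\Lambda(g)=\min\Big\{K,\ \inf_{0\le t\le1/4}\big(\lambda_t(g)+K(1-4t)\big)\Big\}.$$
Note that $\Lambda(g)\le\lambda_{1/4}(g)$. When $\Lambda(g)\ge r$, let $w(g)$ be the first $r$ entries of $\mathrm{word}_{1/4}(g)$. For $a_0<a_1<\dots<a_r$, call $(a_0,\dots,a_{r-1})$ a *shift* of $(a_1,\dots,a_r)$.

**Lemma 10.**

1. $\Lambda$ is $4K$-Lipschitz.
2. If $\|g-g'\|_\infty\le1/8$ and $\Lambda(g),\Lambda(g')\ge r$, then $w(g)=w(g')$.
3. If $g_1=\dots=g_a=0$, then $\Lambda(g+e_a)=\min\{K,\Lambda(g)+1\}$. If also $\Lambda(g)\ge r$, then $w(g+e_a)$ is a shift of $w(g)$.

*Proof.* Put $\delta=\|g-g'\|_\infty$. For every $t\in[0,1/4]$,
$$\Lambda(g')\le\lambda_t(g)+K(1-4t)+4K\delta .$$
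For $t\ge\delta$, this follows from $\lambda_{t-\delta}(g')\le\lambda_t(g)$. For $t<\delta$, it follows from $\Lambda(g')\le K$. Hence $\Lambda(g')\le\Lambda(g)+4K\delta$, which proves part 1.

In part 2, both tuples are prefixes of $\mathrm{word}_{3/8}(g')$ by (W1). Part 3 follows from (W2). ∎

### 6.2 A local clock

**Lemma 11.** Fix an integer $L\ge2$. For some $r=O_L(\log^*Q)$, one can assign to each increasing $r$-tuple from $[Q]$ integers $(\tau,\ell)$, with $L\le\ell\le2L$ and $0\le\tau<\ell$, so that the following holds. The pair $(\tau',\ell')$ of any shift of the tuple satisfies either $(\tau',\ell')=(\tau+1,\ell)$, or $\tau+1=\ell$ and $\tau'=0$.

*Proof.* We use the following theorem [CV, L]. In bounded-degree graphs with distinct vertex identifiers from $[Q]$, a maximal independent set can be chosen by a deterministic rule under which each vertex inspects only its ball of radius $O(\log^*Q)$.

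Apply this rule to the entries of a tuple, joining two entries if they are fewer than $L$ places apart. Mark the chosen entries. Consecutive marks are between $L$ and $2L-1$ places apart.

Let $\tau$ be the distance from the middle entry to the nearest mark at or to its right. Let $\ell$ be the distance from that mark to the preceding mark. If $r$ is a sufficiently large multiple of $\log^*Q$, adding or deleting an entry at either end does not affect the marks within $2L+1$ places of the middle. A shift moves the middle one place to the left, which gives the claim. ∎

### 6.3 Proof of Lemma 9

Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, and write $\mathrm{clip}(x)=\min\{1,\max\{0,x\}\}$. For positive integers $R,\ell$, real $\mu$ and $u\in[0,1]$, let $H_\ell(\mu,u)$ be the normalization of
$$\Big((1-u)e^{\mathrm i\pi\min(\mu,R)}+u\,e^{\mathrm i\pi\min(\mu,R-\ell)},\ \ \min(u,1-u)\,\mathrm{clip}(\mu-R+\ell+1)\Big).$$
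If $\mu\le R-\ell$, the first coordinate has modulus $1$. Otherwise the vector has norm at least $\max\{|1-2u|,\min(u,1-u)\}\ge1/3$. So $H_\ell$ is $C_0$-Lipschitz in each variable, for an absolute constant $C_0$ independent of $R$ and $\ell$. The definition also gives:

- **(H1)** $H_\ell(\mu,u)=(e^{\mathrm i\pi\mu},0)$ for $\mu\le R-\ell-1$.
- **(H2)** $H_\ell(\mu,u)$ does not depend on $\mu$ for $\mu\ge R$.
- **(H3)** $(-1)^\ell H_\ell(\mu-\ell,1)=H_{\ell'}(\mu,0)$ for all $\ell,\ell'$.

Take $L=\lceil8C_0\rceil$, and take $r$ from Lemma 11. Put $R=r+2L+2$ and $K=R+2L$. Define
$$\Theta(g)=\begin{cases}(e^{\mathrm i\pi\Lambda(g)},0)&\text{if }\Lambda(g)<r,\\[2pt](-1)^\tau H_\ell\big(\Lambda(g)-\tau,\ \tau/\ell\big)&\text{if }\Lambda(g)\ge r,\end{cases}$$
where $(\tau,\ell)$ is the pair assigned to $w(g)$. By (H1), the first formula remains valid whenever $\Lambda(g)\le r+1$.

*Lipschitz bound.* Suppose $\|g-g'\|_\infty\le1/(4K)$. By Lemma 10, either both values of $\Lambda$ are at most $r+1$, or both are at least $r$ and $w(g)=w(g')$. In either case
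$$\|\Theta(g)-\Theta(g')\|=O(|\Lambda(g)-\Lambda(g')|)=O(K)\,\|g-g'\|_\infty .$$
Subdividing segments extends this to all $g,g'$. Finally, $K=O(\log^*Q)$.

*Near-antipodality.* Let $g_1=\dots=g_a=0$. Write $\Lambda=\Lambda(g)$ and $\Lambda'=\Lambda(g+e_a)$. If $\Lambda<r$, then $\Lambda'=\Lambda+1\le r+1$, and the two vectors are exactly opposite.

Otherwise $w(g+e_a)$ is a shift of $w(g)$. In both cases of Lemma 11, using (H3) in the second,
$$\Theta(g+e_a)=(-1)^{\tau+1}H_\ell\big(\Lambda'-\tau-1,\ (\tau+1)/\ell\big).$$
If $\Lambda'=\Lambda+1$, the first argument equals $\Lambda-\tau$. If not, then $\Lambda'=K$ and $\Lambda>K-1$. In that case both $\Lambda'-\tau-1$ and $\Lambda-\tau$ are at least $K-2L=R$, so by (H2) we may still replace the first argument by $\Lambda-\tau$. Thus $\|\Theta(g)+\Theta(g+e_a)\|\le C_0/\ell\le1/8$. ∎

### 6.4 Proof of Theorem 2(a)

Take $Y=\{e_1,\dots,e_Q\}$, so that $p=Q$ and $k=1$. Let $\eta$ be a small enough constant multiple of $1/\log^*Q$ that $\Theta$ is $1/(32\eta)$-Lipschitz. Then $\epsilon=\Omega(\eta^3)$. In the stated range, $Q\le Z$ and $Z\to\infty$.

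For $z\in\mathbb R^d$, put
$$f(z)=\big(\langle z,\xi_j\rangle/d\big)_{j\in[Q]}\in\mathbb R^Q.$$
An $a$-resample with base point $x'$ passes the filter if $|f_j(x')|\le\eta$ for all $j\le a$. This test uses only directions that the resample retains, so it is a legitimate filter.

*NO stream.* We have $m=O(\eta^{-2})$ and $\|x\|_2^2\le m^2d$. The seed therefore fails some filter with probability at most
$$2Q\exp\big(-\eta^2d/(2m^2)\big)\le2Q\,n^{-\Omega(\eta^7)}.\tag{2}$$
This is $o(1)$ when $Q\le n^{c/(\log^*n)^7}$ and $c$ is small.

*YES stream.* The block of $\{e_a,e_b\}$ with $a<b$ has level $a$. Its decoys join positions $x'+\xi_a$ and $x'+\xi'_b$. Take the exceptional event to be $\|f(\xi'_b)\|_\infty>\eta$. It has probability at most $2Qe^{-\eta^2d/2}\le Z^{-2010}$.

Consider a non-exceptional resample that passes the filter. Let $g$ be $f(x')$ with its first $a$ coordinates set to zero. Typicality gives $\|f(\xi_a)-e_a\|_\infty\le\eta$. Hence
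$$\|f(x'+\xi'_b)-g\|_\infty\le2\eta,\qquad\|f(x'+\xi_a)-(g+e_a)\|_\infty\le2\eta.\tag{3}$$

Give a vertex at position $z$ the vector $\Theta(f(z))$. By (3) and Lemma 9, the vectors at the ends of the decoy have a sum of norm at most $1/8+4\eta/(32\eta)=1/4$. By Lemmas 7 and 8, the YES graph is $4$-colorable with probability $1-o(1)$. Lemma 6 gives the lower bound $n^{1+\epsilon}$. ∎

### 6.5 Proof of Theorem 2(c)

Use the same $Y$ and filter, now with the constants $r=j+2$, $K=r+2$ and $\eta=1/(32K)$. Then $\epsilon$ is a positive constant. For $Q=\lceil n^{c_j}\rceil$ with $c_j$ small, we have $Q\le Z$, and (2) is $o(1)$.

The increasing $r$-tuples from $[Q]$ can be colored with $O_r(\log^{(r-1)}Q)$ colors so that every tuple differs in color from its shifts [EH]. For a vertex at position $z$, write $\Lambda=\Lambda(f(z))$. If $\Lambda<r+1$, give it the color $\lfloor2\Lambda\rfloor$. Otherwise give it the color of $w(f(z))$, from a separate palette.

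Consider a decoy satisfying (3). Let $v$ be its end near $g$, and $u$ its end near $g+e_a$. By Lemma 10, each perturbation in (3) changes $\Lambda$ by at most $1/4$.

- If $v$ has $\Lambda<r+1$, the value at $u$ is larger by at least $1/2$, so the colors differ.
- Otherwise both ends have $\Lambda\ge r+1$. Their tuples are $w(g)$ and its shift $w(g+e_a)$, so the colors again differ.

Apply Lemma 7 with the monochromatic pairs declared bad, and recolor $S$ with three new colors. With probability $1-o(1)$, the YES graph has chromatic number $O_j(\log^{(j+1)}n)\le\log^{(j)}n$. Lemma 6 completes the proof. ∎

## 7. What remains open

Theorem 2 gives a polynomial gap only when $q$ grows, however slowly among iterated logarithms. For constant $q\ge4$ it loses a power of $\log^*n$ in the exponent, and for $q=3$ it is weaker still.

It remains possible that, for every fixed $q$ and $\delta>0$, space $n^{1+\delta}$ solves $\mathrm{Gap}(q,Q)$ for some constant $Q$. By Theorem 2(a), for $q\ge4$ this $Q$ would have to be a tower of height $\Omega(\delta^{-1/3})$. We also do not know whether the exponent $\varepsilon_q$ is optimal for $q\ge4$.
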